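\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Ig}{\mathcal{I}_{g,1}}
\newcommand{\Mg}{\mathcal{M}_{g,1}}
\newcommand{\Sg}{\mathcal{S}_{g,1}}
\newcommand{\Jg}{\overline{\mathcal{J}}_{g,1}}
\newcommand{\Ho}{\mathrm{H}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\br}{br}
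\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\title{Homological stability for moduli of integral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove analogues of Harer's stability theorem and of the Mumford conjecture for the moduli stack of all integral complex projective curves of arithmetic genus $g$ with a smooth marked point. No restriction is placed on the singularities. In degrees at most $g$, the integral cohomology of this stack is the polynomial ring on $\psi$ and the $\lambda$-classes, and the first relation among these classes occurs in degree exactly $2g$. We also compute the stable cohomology of the universal compactified Jacobian and of the closure of the locus of smooth curves. The proofs go through a stability theorem for the variety of subalgebras of codimension $g$ in $\C[[t]]$.
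\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $\Mg$ be the moduli stack of smooth complex curves of genus $g$ with one marked point. By Harer's theorem~\cite{Har}, its homology in a fixed degree does not depend on $g$ once $g$ is large. By the theorem of Madsen and Weiss~\cite{MW}, conjectured by Mumford~\cite{Mum83}, the map
\[
\Q[\psi,\kappa_1,\kappa_2,\dots]\to \Ho^*(\Mg;\Q)
\]
is an isomorphism in that range (see~\cite{Loo} for the marked point).

\subsubsection{}
Now drop the smoothness assumption. Let $\Ig$ be the stack of pairs $(C,p)$, where $C$ is a reduced and irreducible projective curve of arithmetic genus $g$ and $p$ is a smooth point of $C$. This is the moduli problem behind the Krichever correspondence: together with a formal coordinate $z$ at $p$, such a pair is encoded by the subalgebra $\OO(C-p)$ of $\C((z))$, see~\cite{MP,Pol}.

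The stack $\Ig$ is not separated. For large $g$ it is also reducible and singular, because there are integral curves which cannot be smoothed~\cite{Mum75}. Its irreducible components are not known in general.

\subsubsection{}
There are nevertheless natural cohomology classes. Write $\pi$ for the universal curve, $\E=(R^1\pi_*\OO)^\vee$ for the Hodge bundle and $\LL$ for the cotangent line at $p$, and put
\[
\lambda_i=c_i(\E),\qquad \psi=c_1(\LL).
\]
Liou and Schwarz~\cite{LS} introduced the ring generated by these classes, in the form of circle-equivariant cohomology of the Krichever locus, and found relations in it. With Xu~\cite{LSX}, they bounded this ring from above and from below for $g\le 6$, and left its determination open. Bozlee~\cite{Boz24,Boz26} has recently proved connectedness theorems for the larger stack of all reduced curves. To our knowledge, no cohomology group of $\Ig$ of positive degree has been computed for general $g$.

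\subsection{The goal of this paper}
We answer for $\Ig$ the questions which Harer and Madsen--Weiss answered for $\Mg$:
\begin{enumerate}[(i)]
\item Does the cohomology stabilize as $g\to\infty$?
\item Do the tautological classes generate it in low degrees?
\item Up to which degree are they algebraically independent?
\end{enumerate}
The answers hold with integer coefficients. They require no knowledge of the components of $\Ig$ or of its singularities.

\subsection{An outline of the results and the strategy}
Throughout, $g\geq 2$ and $r=\lfloor g/2\rfloor$, so that $2r+1\ge g$. The main result is the following.

\begin{thm}[\S\ref{ss:main}]\label{thm:A}
The map $\Ig\to BU(g)\times BU(1)$ classifying $(\E,\LL)$ is $(2r+1)$-connected, and
\[
\Z[\psi,\lambda_1,\dots,\lambda_g]\to \Ho^*(\Ig;\Z)
\]
is an isomorphism in degrees $\le 2r+1$.
\end{thm}

For question (iii) we obtain the exact range.

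\begin{thm}[\S\ref{ss:relations}]\label{thm:B}
The homomorphism of Theorem~\ref{thm:A} is injective in degrees $<2g$. In degree $2g$, its kernel contains $\sum_{i=0}^g(-1)^i\lambda_i\psi^{g-i}$.
\end{thm}

\subsubsection{Compactified Jacobians}
Let $\Jg\to\Ig$ be the universal compactified Jacobian. Its fiber over $(C,p)$ parametrizes torsion-free sheaves $\mathcal F$ of rank one with $\chi(\mathcal F)=1-g$, together with a trivialization of $\mathcal F|_p$. Put $\mu_i=c_i(-R\pi_*\mathcal F)$.

\begin{thm}[\S\ref{ss:jac}]\label{thm:C}
The map
\[
\Z[\psi,\lambda_1,\dots,\lambda_g,\mu_1,\dots,\mu_g]\to \Ho^*(\Jg;\Z)
\]
is an isomorphism in degrees $\le 2r+1$.
\end{thm}

\subsubsection{Smoothable curves}
Let $\Sg$ be the closure of $\Mg$ in $\Ig$. Although its points have no known description, its stable cohomology can be computed as well.

\begin{thm}[\S\ref{ss:smoothable}]\label{thm:D}
The map $\Z[\psi,\lambda_1,\dots,\lambda_g]\to \Ho^*(\Sg;\Z)$ is an isomorphism in degrees $\le 2\lfloor\sqrt{g-1}\rfloor+1$.
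\end{thm}

\begin{rmk}
On $\Mg$, the $\lambda$-classes generate the same $\Q$-algebra as the odd $\kappa$-classes~\cite{Mum83}. Hence, for large $g$, the class $\kappa_2$ does not extend from $\Mg$ to $\Sg$. Neither does Mumford's relation $\lambda_1^2=2\lambda_2$.
\end{rmk}

\subsubsection{Reduction to subalgebras}
Let $T_g$ be the projective variety of subalgebras of codimension $g$ in $\C[[t]]$. Its points correspond to rational curves with a single unibranch singularity.

We present each pointed curve as a cover of $\PP^1$ which is totally ramified at the marked point. Because all singularities are allowed, the morphism sending such a cover to its branch divisor is proper (Proposition~\ref{prop:proper}). Moving the branch points to the origin then identifies the homotopy type of $\Ig$ with that of a homotopy quotient of $T_g$ by the circle.

\subsubsection{Stability for subalgebras}
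The variety $T_g$ lies in a Grassmannian which is a model for $BU(g)$. We show that it contains every Schubert cell of dimension at most $r$. Its intersections with the other cells are given by complicated equations, which we never solve. It is enough to know that each of them has an affine space of dimension $r+1$ as a factor, since it then has no compactly supported cohomology in low degrees. The outcome is that $T_g\to BU(g)$ is $(2r+1)$-connected (Theorem~\ref{thm:T}).

\subsection{Links to the literature}
\subsubsection{}
Varieties of subalgebras were introduced by Ishii~\cite{Ish}, who called them territories, stratified them by numerical semigroups, and proved that they are connected. See~\cite{BGS,Ham} for later work. Bozlee~\cite{Boz26} studies a Grassmannian inside each territory, as well as the action of coordinate changes. Both appear in \S\ref{sec:subalgebras}. The first normal form used there is the classical Puiseux parametrization of a branch, as in~\cite{Zar}.

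\subsubsection{}
The $\Gm$-action which degenerates a pointed curve to a monomial curve is due to Pinkham~\cite{Pin}; see also~\cite{Pol}. Covers totally ramified over $\infty$ are the basis of Bianchi's proof of the Mumford conjecture~\cite{Bia,DP}, and branch morphisms for singular sources appear in~\cite{FP}. The contraction onto a central fiber is familiar from Hitchin systems.

\subsubsection{}
For smooth curves, the counterpart of Theorem~\ref{thm:C} is due to Ebert and Randal-Williams~\cite{ERW}. An earlier example of a very singular moduli space with the homotopy type of a Grassmannian is the Hilbert scheme of points of $\A^\infty$~\cite{HJNTY}.

\subsection{Future work}
\subsubsection{The optimal range}
Theorems~\ref{thm:A} and~\ref{thm:B} place the first degree in which $\Z[\psi,\lambda_1,\dots,\lambda_g]\to\Ho^*(\Ig;\Z)$ fails to be bijective between $2r+2$ and $2g$. We do not determine this degree. We also do not know whether Theorem~\ref{thm:D} holds in a linear range.

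\subsubsection{Other markings}
The contraction uses that there is exactly one marked point. The stable cohomology of the stacks of integral curves with no marked point, or with several, remains open.

\subsection{An outline of the paper}
Notation is fixed in \S\ref{sec:prelim}, and \S\ref{sec:generalities} contains the topological tools. In \S\ref{sec:subalgebras} we treat subalgebras of $\C[[t]]$ and their modules. We construct the branch morphism in \S\ref{sec:branch} and prove the four theorems in \S\ref{sec:cohomology}.

\section{Preliminaries}\label{sec:prelim}
This section sets up coordinates on Schubert cells and records the one result on Weierstrass points that we need.

\subsection{Notation and conventions}
We work over $\C$, with the classical topology. A variety is reduced, but may be reducible or empty. Cohomology has integer coefficients unless stated otherwise. A map is $d$-connected if it is bijective on $\pi_i$ for $i<d$ and surjective on $\pi_d$. The set $\N$ contains $0$.

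An object of $\Ig$ is a flat proper family of geometrically integral curves of arithmetic genus $g$, with a section through the smooth locus. Embedding by $\OO((2g+1)p)$ presents $\Ig$ as a quotient stack of finite type. The homotopy type of a quotient stack is that of the Borel construction. The morphism $\Jg\to\Ig$ is representable and proper~\cite{AK}.

\subsection{Lattices}
\subsubsection{}
Let $\oo=\C[[t]]$. A \emph{lattice} is a linear subspace $W\subset\oo$ containing $t^j\oo$ for some $j$. Let $\Gr$ be the space of lattices of codimension $g$, and let $\Gr_1\subset\Gr$ consist of those containing $1$. For $W\in\Gr_1$, put $W_+=W\cap t\oo$.

Both $\Gr$ and $\Gr_1$ are increasing unions of finite-dimensional Grassmannians. Each is a model for $BU(g)$, with universal bundle $Q=\oo/W$.

\subsubsection{}\label{sss:cells}
The orders of vanishing of the nonzero elements of $W\in\Gr$ form a set $\Delta\subset\N$. Its complement consists of $g$ integers, called the \emph{gaps}. The lattices with a given $\Delta$ form a Schubert cell. Each has a unique topological basis of the form
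\[
w_a=t^a+\sum_{\ell\notin\Delta,\ \ell>a}x_{a,\ell}\,t^\ell\qquad(a\in\Delta),
\]
and the $x_{a,\ell}$ are affine coordinates on the cell. The cells of $\Gr_1$ are indexed by the sets $S=\Delta$ containing $0$. Their coordinates are the $x_{a,\ell}$ with $a>0$. These cells make $\Gr$ and $\Gr_1$ into CW complexes.

\subsubsection{}
For such a set $S\ni0$, let $m$ be its least positive element and $F$ its largest gap. Let $\wt(S)$ be the complex dimension of its cell in $\Gr_1$, that is, the number of pairs $0<a<\ell$ with $a\in S$ and $\ell\notin S$. Put $c=g+1-m$. There are $c$ gaps above $m$, and there are $F-g$ positive elements of $S$ below $F$. Since $c+m=g+1$,
\begin{equation}\label{eq:max}
\max(c,m)\ge r+1 .
\end{equation}

\subsection{Semigroups}
If $S$ is closed under addition, it is a \emph{numerical semigroup} of genus $g$, and then $F\le 2g-1$. We call $S$ \emph{primitive} if $F<2m$. A primitive set is automatically a semigroup. The \emph{Weierstrass semigroup} of $(C,p)$ is the set of pole orders at $p$ of the regular functions on $C-p$.

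The following result is used only for Theorem~\ref{thm:D}.

\begin{thm}[Eisenbud--Harris~\cite{EH}, Komeda~\cite{Kom}; see also~\cite{Pfl}]\label{thm:EHK}
Let $S$ be primitive of genus $g$, with $\wt(S)\le g-1$. Then the locus in $\Mg$ where the Weierstrass semigroup equals $S$ has an irreducible component of codimension $\wt(S)$.
\end{thm}

\section{Some generalities on connectivity}\label{sec:generalities}
In \S\ref{ss:discard} we give a criterion for a subvariety of a Grassmannian to approximate it in low degrees. In \S\ref{ss:contract} we recall how a contracting action concentrates a homotopy type in one fiber. Neither requires smoothness.

\subsection{Discarding strata}\label{ss:discard}
Let $G$ be $\Gr_1$ or $\Gr_1\times\Gr$, with its decomposition into Schubert cells or products of Schubert cells.

\begin{prop}\label{prop:discard}
Let $Z\subset G$ be a projective subvariety and let $n\ge1$. Let $P\subset Z$ be a closed subset which is a union of cells of $G$. Suppose that every cell $\Omega$ of $G$ not contained in $P$ satisfies
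\begin{enumerate}[(i)]
\item $\dim_\C\Omega\ge n$, and
\item $Z\cap\Omega\simeq\A^n\times V$ for some variety $V$.
\end{enumerate}
Then $Z\to G$ is $(2n-1)$-connected, and $\Ho^i(G)\to\Ho^i(Z)$ is bijective for $i\le 2n-1$.
\end{prop}

\begin{proof}
Let $\mathcal L$ be any local system of abelian groups on $Z$. Its restriction to a stratum $\A^n\times V$ is pulled back from $V$, so
\[
\Ho^i_c(\A^n\times V;\mathcal L)\simeq\Ho^{i-2n}_c(V;\mathcal L)=0\qquad(i<2n).
\]
Adding the strata to $P$ in order of increasing $\dim\Omega$ gives a finite filtration of $Z$ by closed subsets. Hence
\begin{equation}\label{eq:vanish}
\Ho^i(Z,P;\mathcal L)=\Ho^i_c(Z-P;\mathcal L)=0\qquad(i<2n).
\end{equation}

All cells of $G$ have even real dimension. By (i), the map $\Ho^i(G)\to\Ho^i(P)$ is therefore bijective for $i\le 2n-1$. It factors through $\Ho^i(Z)\to\Ho^i(P)$, which is injective in this range by~\eqref{eq:vanish}. This proves the statement on cohomology.

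The complex $P$ has one $0$-cell and no $1$-cell, so it is simply connected. By~\eqref{eq:vanish}, the map $\Ho^0(Z;\mathcal L)\to\Ho^0(P;\mathcal L)$ is bijective for every $\mathcal L$. Taking $\mathcal L=\Z$ shows that $Z$ is connected. Taking for $\mathcal L$ the module of all functions $\pi_1Z\to\Z$ shows that $\pi_1Z$ is trivial. Taking $\mathcal L=\Q/\Z$ in~\eqref{eq:vanish} gives $\Ho_i(Z,P)=0$ for $i<2n$. By the relative Hurewicz theorem, $P\to Z$ is $(2n-1)$-connected. So is $P\to G$, by (i), and hence so is $Z\to G$.
\end{proof}

\subsection{Contracting actions}\label{ss:contract}
Let $Z$ be a separated algebraic space of finite type with an action of $\Gm$.

\begin{lem}\label{lem:contract}
Let $\beta\colon Z\to\A^b$ be proper and equivariant, for a linear action on $\A^b$ with positive weights. Then the inclusion of $Z_0=\beta^{-1}(0)$ in $Z$ is a weak equivalence.
\end{lem}

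\begin{proof}
Let $Z^\epsilon$ be the preimage of the open polydisc of radius $\epsilon$. The action of $s\in(0,1]$ preserves $Z^\epsilon$, and for small $s$ it carries any given compact subset of $Z$ into $Z^\epsilon$. Thus $Z^\epsilon\to Z$ is a weak equivalence.

The analytic pair $(Z,Z_0)$ can be triangulated, so $Z_0$ is a deformation retract of a neighborhood $V$. By properness, $Z^\epsilon\subset V$ for some $\epsilon$. In the chain
\[
Z_0\to Z^\epsilon\to V\to Z
\]
both composites of two consecutive maps are weak equivalences. Hence all three maps are.
\end{proof}

\begin{lem}\label{lem:LH}
Let $\psi\in\Ho^2([Z/\Gm])$ be the pullback of a generator of $\Ho^2(B\Gm)$. Let $\gamma_1,\dots,\gamma_j$ be classes of positive even degree on $[Z/\Gm]$. If $\Z[\gamma_1,\dots,\gamma_j]\to\Ho^*(Z)$ is bijective in degrees $\le d$, then so is
\[
\Z[\psi,\gamma_1,\dots,\gamma_j]\to\Ho^*([Z/\Gm]).
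\]
\end{lem}

\begin{proof}
The Serre spectral sequence of $Z\to[Z/\Gm]\to B\Gm$ has $E_2=\Z[\psi]\otimes\Ho^*(Z)$. By assumption, all elements of total degree $\le d$ are permanent cycles. Hence $E_2=E_\infty$ in total degrees $\le d$.
\end{proof}

\section{Subalgebras of $\C[[t]]$}\label{sec:subalgebras}
We split affine spaces off the strata of $T_g$ in \S\ref{ss:normal} and deduce stability in \S\ref{ss:stabT}. The same is done for modules in \S\ref{ss:modules}. Finally, \S\ref{ss:gaps} contains the combinatorial input for Theorem~\ref{thm:B}.

\subsection{Normal forms}\label{ss:normal}
\subsubsection{}
Let $T_g\subset\Gr_1$ be the closed set of lattices $B$ which are subalgebras. The set of orders of such a $B$ is a numerical semigroup, so $B\supset t^{2g}\oo$. Thus $T_g$ is a projective variety. Write $T_S$ for its intersection with the cell of $S$.

For $\tau\in t+t^2\oo$, let $\sigma_\tau$ be the automorphism $w(t)\mapsto w(\tau)$ of $\oo$. These automorphisms form a group $U$, which acts on $T_g$ and preserves each $T_S$.

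\begin{prop}\label{prop:normal}
Let $Z\subset T_S$ be a $U$-stable closed subvariety. Then
\begin{enumerate}[(i)]
\item $Z\simeq\A^{c}\times Z'$, where $Z'=\{B\in Z: t^m\in B\}$;
\item $Z\simeq\A^{F-g}\times Z''$ for a closed subvariety $Z''\subset Z$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For $y=(y_\ell)\in\A^c$, indexed by the gaps $\ell>m$, let $\tau(y)\in t+t^2\oo$ be the $m$-th root of $t^m+\sum y_\ell t^\ell$. If $B\in Z'$, then $\sigma_{\tau(y)}B$ lies in $Z$ and contains $\tau(y)^m$. This element must be its basis vector $w_m$. Hence $(y,B)\mapsto\sigma_{\tau(y)}B$ is a bijection $\A^c\times Z'\to Z$, whose inverse reads off $y_\ell=x_{m,\ell}$ and applies $\sigma_{\tau(y)}^{-1}$. Both maps are morphisms, since the coefficients of $\tau(y)$ and of its compositional inverse are polynomials in $y$.

(ii) For $y=(y_a)\in\A^{F-g}$, indexed by the $a\in S$ with $0<a<F$, put
\[
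\eta_y=\Big(t^{-F-1}-\sum_a y_a t^{-a-1}\Big)dt .
\]
For $B\in T_S$ we have $\Res(w_a\eta_y)=x_{a,F}-y_a$ when $0<a<F$, and the other basis vectors pair to zero with $\eta_y$. So $B$ is annihilated by $\eta_y$ for exactly one $y$, namely $y_a=x_{a,F}$.

Define $\tau(y)\in t+t^2\oo$ by
\[
\tau(y)^{-F}=t^{-F}-\sum_a \tfrac{F}{a}\,y_a t^{-a}.
\]
Differentiating gives $\sigma_{\tau(y)}\eta_0=\eta_y$. Let $Z''$ consist of the $B\in Z$ annihilated by $\eta_0$. Since residues are invariant under $U$, the map $(y,B)\mapsto\sigma_{\tau(y)}B$ is an isomorphism $\A^{F-g}\times Z''\to Z$, as in (i).
\end{proof}

When $S$ is not primitive, the largest gap provides further free parameters.

\begin{prop}\label{prop:free}
Let $S$ be a numerical semigroup of genus $g$ which is not primitive. Then $T_S\simeq\A^{r+1}\times V$ for some variety $V$.
\end{prop}

\begin{proof}
Write $T_S\simeq\A^c\times T_S'$ as in Proposition~\ref{prop:normal}(i). Let $v$ be the number of $a\in S$ with $m<a<2m$. Given $B\in T_S'$, change the $v$ coordinates $x_{a,F}$ with $m<a<2m$ arbitrarily, and call the resulting lattice $\widetilde B$. It still contains $t^m$, and
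\[
\widetilde B_+\subset B_++\C t^F,\qquad \widetilde B\cap t^{2m}\oo=B\cap t^{2m}\oo .
\]
Therefore
\[
\widetilde B_+\cdot\widetilde B_+\subset B_+\cdot B_++t^{F+1}\oo\subset (B\cap t^{2m}\oo)+t^{F+1}\oo\subset\widetilde B ,
\]
and $\widetilde B$ is a subalgebra. So $T_S'$ is invariant under translation in these $v$ coordinates, and $T_S$ has $\A^{c+v}$ as a factor.

Of the $c$ gaps above $m$, at most $c-1$ lie below $2m$. Hence $v\ge(m-1)-(c-1)$. It follows that $c+v\ge\max(c,m)$, and we conclude by~\eqref{eq:max}.
\end{proof}

\subsection{Homological stability}\label{ss:stabT}

\begin{thm}\label{thm:T}
The inclusion $T_g\to\Gr_1$ is $(2r+1)$-connected, and
\[
\Z[c_1(Q),\dots,c_g(Q)]\to\Ho^*(T_g)
\]
is bijective in degrees $\le 2r+1$.
\end{thm}

\begin{proof}
Let $P\subset\Gr_1$ be the union of the cells with $S$ primitive. Equivalently,
\[
P=\bigcup_{j=1}^{g+1}\{W: t^{2j}\oo\subset W_+\subset t^j\oo\}.
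\]
This description shows that $P$ is closed and lies in $T_g$. We apply Proposition~\ref{prop:discard} with $n=r+1$. Condition (ii) is Proposition~\ref{prop:free}, as $T_S$ is empty when $S$ is not a semigroup.

For condition (i), suppose that $F\ge 2m$. The coordinates $x_{m,\ell}$ give $\wt(S)\ge c$. Together with the coordinates $x_{a,F}$, they give
\[
\wt(S)\ge c+(F-g)-1=F-m\ge m .
\]
So $\wt(S)\ge r+1$ by~\eqref{eq:max}.
\end{proof}

\subsection{Modules}\label{ss:modules}
Let $J_g\subset T_g\times\Gr$ be the closed set of pairs $(B,M)$ with $BM\subset M$. Such an $M$ contains an element of order at most $g$, and hence contains $t^{3g}\oo$. So $J_g$ is a projective variety.

\begin{thm}\label{thm:J}
The map $\Ho^*(\Gr_1\times\Gr)\to\Ho^*(J_g)$ is bijective in degrees $\le 2r+1$.
\end{thm}

\begin{proof}
The cells of $\Gr_1\times\Gr$ are indexed by pairs $(S,\Delta)$. Let $\delta$ be the least element of $\Delta$ and $\phi$ its largest gap. Let $P$ be the union of the cells with $F<2m$ and $\phi<\delta+m$. This is the finite union, over $i$ and $j$, of the closed sets
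\[
\{(W,M):\ t^{2j}\oo\subset W_+\subset t^j\oo,\quad t^{i+j}\oo\subset M\subset t^i\oo\},
\]
each of which lies in $J_g$. We check the conditions of Proposition~\ref{prop:discard}, with $n=r+1$, for a cell outside $P$.

Suppose first that $\phi<\delta+m$, so that $S$ is not primitive. For any $B\in T_S$ and any $M$ in the cell of $\Delta$, we have $B_+M\subset t^{\delta+m}\oo\subset M$. The stratum of $J_g$ is thus the product of $T_S$ with the cell of $\Delta$. Both conditions follow from the proof of Theorem~\ref{thm:T}.

Now suppose that $\phi\ge\delta+m$. The cell of $\Delta$ has $\phi-\delta\geq m$ coordinates of the form $x_{\delta,\ell}$ or $x_{a,\phi}$, and $\wt(S)\ge c$. So the product cell has dimension at least $c+m=g+1$. For condition (ii) we split off three affine spaces in turn.
\begin{enumerate}[(a)]
\item The group $U$ acts on pairs. As in Proposition~\ref{prop:normal}(i), we split off $\A^c$ and arrange that $t^m\in B$.
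\item Let $u$ be the number of gaps of $\Delta$ above $\delta$. Dividing $M$ by the unit $w_\delta/t^\delta$, we split off $\A^u$ and arrange that $t^\delta\in M$.
\item Let $v$ be the number of $a\in\Delta$ with $\delta<a<\delta+m$. Changing the corresponding coordinates $x_{a,\phi}$ of $M$ gives a lattice $\widetilde M$ with
\[
B_+\widetilde M\subset (M\cap t^{\delta+m}\oo)+t^{\phi+1}\oo\subset\widetilde M .
\]
This splits off $\A^v$.
\end{enumerate}
At most $u-1$ gaps lie between $\delta$ and $\delta+m$, so $v\ge m-u$. Hence $c+u+v\ge g+1\geq r+1$.
\end{proof}

\subsection{Symmetric polynomials in the gaps}\label{ss:gaps}
Write $e(S)$ for the number of minimal generators of a numerical semigroup $S$. Removing a minimal generator from $S$ leaves a numerical semigroup.

\begin{lem}\label{lem:generators}
Let $\ell$ be a minimal generator of $S\ne\N$. Then $e(S-\{\ell\})\ge e(S)-1$. If $\ell$ is one of the two smallest minimal generators, then $e(S-\{\ell\})\ge e(S)$.
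\end{lem}

\begin{proof}
The other minimal generators remain minimal generators, which gives the first claim.

Let $m<m'$ be the two smallest minimal generators, and let $\ell\in\{m,m'\}$. It suffices to show that $m+m'$ is a minimal generator of $S-\{\ell\}$. Suppose that $m+m'=a+a'$ with $a,a'\in S-\{0,\ell\}$. Then $\{a,a'\}\ne\{m,m'\}$, so $a$ and $a'$ lie strictly between $m$ and $m'$. They are therefore multiples of $m$. So is $m'$, which is a contradiction.
\end{proof}

The next proof chooses the variables one at a time, in the manner of the combinatorial Nullstellensatz~\cite{Alo}.

\begin{prop}\label{prop:gaps}
Let $\Phi\in\Q[x_1,\dots,x_g]$ be a nonzero symmetric polynomial of degree at most $g-1$. Then there is a numerical semigroup of genus $g$, with gaps $\ell_1,\dots,\ell_g$, such that $\Phi(\ell_1,\dots,\ell_g)\ne0$.
\end{prop}

\begin{proof}
Put $\Phi_g=\Phi$. For $i=g,\dots,1$, let $a_i$ be the degree of $\Phi_i$ in $x_i$, and let $\Phi_{i-1}\in\Q[x_1,\dots,x_{i-1}]$ be the coefficient of $x_i^{a_i}$ in $\Phi_i$. Then $\prod x_i^{a_i}$ is the lexicographically leading monomial of $\Phi$. By symmetry, $a_1\le\dots\le a_g$. Let $z$ be the number of $a_i$ equal to $0$. Since $\sum a_i\le g-1$, we have $z\geq 1$ and
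\begin{equation}\label{eq:budget}
\sum_{i>z}(a_i-1)\le z-1 .
\end{equation}

Starting from $S_0=\N$, we construct semigroups $S_i=S_{i-1}-\{\ell_i\}$ such that $\Phi_i(\ell_1,\dots,\ell_i)\ne0$. At step $i$, the polynomial $\Phi_i(\ell_1,\dots,\ell_{i-1},x_i)$ is nonzero of degree $a_i$. Provided that $e(S_{i-1})\ge a_i+1$, we can and do choose $\ell_i$ among the $a_i+1$ smallest minimal generators of $S_{i-1}$.

The first $z$ steps remove $1,\dots,z$, so $e(S_z)=z+1$. By Lemma~\ref{lem:generators}, a step $i>z$ lowers $e$ by at most $a_i-1$. For $j>z$, inequality~\eqref{eq:budget} therefore gives
\[
e(S_{j-1})\ge z+1-\sum_{z<i<j}(a_i-1)\ge a_j+1 .
\]
So every step can be carried out, and $S_g$ is the required semigroup.
\end{proof}

\section{The branch morphism}\label{sec:branch}
In \S\ref{ss:covers} we replace $\Ig$ by a space of branched covers of $\PP^1$. We prove in \S\ref{ss:proper} that its branch morphism is proper, and identify the central fiber with $T_g$ in \S\ref{ss:fiber}.

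\subsection{Covers of the line}\label{ss:covers}
\subsubsection{}
Put $N=2g$. Let $Y$ be the stack of tuples $(C,p,\xi,f)$, where $(C,p)\in\Ig$, where $\xi$ is a nonzero cotangent vector at $p$, and where $f\in\Ho^0(C,\OO(Np))$ has leading coefficient $\xi^{-N}$ at $p$. There is a unique formal parameter $z$ at $p$ with $dz|_p=\xi$ and $z^{-N}=f$. We put $t=1/z$.

An automorphism of such a tuple fixes $z$. It is therefore the identity, since $C$ is integral. As we are in characteristic zero, it follows that $Y$ is an algebraic space of finite type.

\subsubsection{}\label{sss:affinebundle}
Let $\Gm$ act on $Y$ by
\[
s\cdot(C,p,\xi,f)=(C,p,s^{-1}\xi,s^Nf),
\]
so that $t$ is replaced by $st$. On an integral curve, a line bundle of degree at least $2g-1$ has no $\Ho^1$. Hence $[Y/\Gm]\to\Ig$ is a torsor under a vector bundle of rank $h^0(\OO((N-1)p))=g$. In particular it is a weak equivalence, and it remains one after any base change. The class $\psi$ is the pullback of a generator of $\Ho^2(B\Gm)$.

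\subsubsection{}
In any family, $f\colon C\to\PP^1$ is finite and flat of degree $N$, and generically \'etale on each fiber. Its discriminant is thus a relative effective Cartier divisor on $\PP^1$, of degree $-2\deg f_*\OO_C=2(g+N-1)$.

Let $u$ be the coordinate on $\A^1\subset\PP^1$. Formally at $\infty$ the cover is $z^N=1/u$. So the discriminant is the sum of $(N-1)\infty$ and a divisor of degree $b=2g+N-1$ contained in $\A^1$. The monic equation $D(u)$ of the latter defines a morphism
\[
\br\colon Y\to\A^b .
\]
It is equivariant for a linear action on $\A^b$ with weights $N,2N,\dots,bN$.

\subsection{Properness}\label{ss:proper}

\begin{prop}\label{prop:proper}
The morphism $\br$ is proper. In particular, $Y$ is separated.
\end{prop}

\begin{proof}
We use the valuative criterion. Let $R\supset\C$ be a discrete valuation ring, with fraction field $K$, residue field $k$ and uniformizer $\varpi$. Let $(C_K,p,\xi,f)\in Y(K)$, and assume that its polynomial $D$ lies in $R[u]$. Put $A_K=\OO(C_K-p)$.

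\emph{Uniqueness.} Let $C$ be an extension over $R$, and let $A=\OO(C-p)$. Then $A$ is finite over $R[u]$, $A[1/\varpi]=A_K$, and $A/\varpi A$ is a domain. If $a\in A$ and $a/\varpi$ is integral over $R[u]$, then $a$ is nilpotent modulo $\varpi$, so $a/\varpi\in A$. Hence $A$ is the integral closure of $R[u]$ in $A_K$. The filtration of $A$ by pole order is induced from $A_K$, and $C$ is the $\operatorname{Proj}$ of its Rees algebra. So $C$ is determined by the generic fiber, and so are $p$, $\xi$ and $f$.

\emph{Existence.} We are free to extend $R$, so let $R=k[[\varpi]]$ with $k$ algebraically closed. Let $\widetilde C$ be the normalization of $\PP^1_R$ in the function field of $C_K$. It is finite over $\PP^1_R$. It is also flat over $\PP^1_R$, because a normal surface is Cohen--Macaulay.

By Abhyankar's lemma, after a further ramified extension of $R$, the map $\widetilde C\to\PP^1_R$ is unramified over the generic point of the special fiber. By purity of the branch locus, it is then \'etale away from $\{D=0\}$ and the section $\infty$. These two loci are disjoint, since $D$ is monic.

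Now pull $\widetilde C$ back to $R[[1/u]]$. We obtain a normal cover branched only along the regular divisor $1/u=0$, in residue characteristic zero. Such a cover is a disjoint union of Kummer covers $z^e=1/u$~\cite[XIII, \S5]{SGA1}. The generic fiber is totally ramified over $\infty$, so there is only one of these, and $e=N$. Thus $p$ extends to a section along which $\widetilde C$ is smooth over $R$. Multiplying $z$ by a root of unity, we may assume that $dz|_p$ extends $\xi$.

The special fiber $\widetilde C_k$ is finite and flat over $\PP^1_k$. So it has no embedded points, and each of its components contains the unique point above $\infty$. That point is smooth. Hence $\widetilde C_k$ is integral.

Finally, put $\widetilde A=\OO(\widetilde C-p)$ and $A=\widetilde A\cap A_K$. The quotient $\widetilde A/A$ embeds in $\widetilde A[1/\varpi]/A_K$. It is therefore $\varpi$-torsion free and killed by the discriminant $D$. Glue $\Spec A$ to $\widetilde C-\{D=0\}$ along $\Spec A[1/D]$. The result is a scheme $C$, finite over $\PP^1_R$ and flat over $R$, with generic fiber $C_K$. The map $A/\varpi A\to\widetilde A/\varpi\widetilde A$ is injective, so $C_k$ is integral. Its arithmetic genus is $g$, by flatness. Hence $(C,p,\xi,f)\in Y(R)$.
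\end{proof}

\subsection{The central fiber}\label{ss:fiber}
\subsubsection{}
For $B\in T_g$, glue $\Spec(B\cap\C[t])$ to $\PP^1-\{0\}$ to obtain a curve $C_B$. Its normalization $\nu\colon\PP^1\to C_B$ satisfies $\nu_*\OO/\OO=\oo/B$. So $C_B$ has arithmetic genus $g$, and $\Ho^1(C_B,\OO)=\oo/B$. Since $t^N\in B$, we get a point $(C_B,\infty,d(1/t),t^N)$ of $Y$.

The construction works in families because $Q$ is locally free. It defines a morphism
\[
\iota\colon T_g\to Y,\qquad \iota^*\E\simeq Q^\vee .
\]

\begin{lem}\label{lem:fiber}
The morphism $\iota$ is a bijection from $T_g$ onto $\br^{-1}(0)$.
\end{lem}

\begin{proof}
The image lies in $\br^{-1}(0)$. The map is injective, since $B$ is recovered from the expansions in $t$ of the functions on $C_B-\infty$.

Conversely, let $(C,p,\xi,f)$ have $D=u^b$. Then $C$ is \'etale over $\Gm$. Its normalization is a connected cover of $\PP^1$ branched only over $0$ and $\infty$, so it is $\PP^1$ with coordinate $t$. Therefore $\OO(C-p)$ is a subalgebra of $\C[t]$ of codimension $g$, and the quotient is killed by a power of $u=t^N$. Its closure in $\oo$ is a preimage of the given point.
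\end{proof}

\begin{cor}\label{cor:core}
Let $\mathcal Z\to\Ig$ be representable and proper, and put $Z=\mathcal Z\times_{\Ig}Y$. Then
\[
[Z/\Gm]\to\mathcal Z\qquad\text{and}\qquad \mathcal Z\times_{\Ig}T_g\to Z
\]
are weak equivalences.
\end{cor}

\begin{proof}
The first map was treated in \S\ref{sss:affinebundle}. The composite $Z\to Y\to\A^b$ is equivariant, and it is proper by Proposition~\ref{prop:proper}. By Lemma~\ref{lem:fiber}, the map from $\mathcal Z\times_{\Ig}T_g$ to its central fiber is a continuous bijection of compact Hausdorff spaces, hence a homeomorphism. Now apply Lemma~\ref{lem:contract}.
\end{proof}

\section{Cohomology of $\Ig$}\label{sec:cohomology}
We now prove the theorems of the introduction. Three of them follow by applying Corollary~\ref{cor:core} to $\Ig$, $\Jg$ and $\Sg$. The remaining one follows by restriction to monomial curves.

\subsection{Homological stability}\label{ss:main}
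\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Corollary~\ref{cor:core}, the map $\iota\colon T_g\to Y$ is a weak equivalence, and $\iota^*\lambda_i=(-1)^ic_i(Q)$. Theorem~\ref{thm:T} and Lemma~\ref{lem:LH} give the statement on cohomology.

The map $\Ig\to BU(g)\times BU(1)$ lies over $BU(1)$. On homotopy fibers, it is the map $Y\to BU(g)$ classifying $\E$. This map is $(2r+1)$-connected by Theorem~\ref{thm:T}, since passing to the dual bundle is a self-equivalence of $BU(g)$. Hence the map of total spaces is $(2r+1)$-connected too.
\end{proof}

\subsection{Tautological relations}\label{ss:relations}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $S$ be a numerical semigroup with gaps $\ell_1,\dots,\ell_g$, and let $B$ be the lattice with basis $t^a$, $a\in S$. Scaling $t$ gives an action of $\Gm$ on $(C_B,\infty)$, and hence a morphism $B\Gm\to\Ig$. The line $\LL^\vee$ is spanned by the class of $t$, and $\Ho^1(C_B,\OO)$ has basis $t^{\ell_1},\dots,t^{\ell_g}$. So $\psi$ pulls back to a generator of $\Ho^2(B\Gm)$, and $\E$ pulls back to $\bigoplus_j\LL^{\otimes\ell_j}$. Thus $\lambda_i$ pulls back to $e_i(\ell_1,\dots,\ell_g)\psi^i$, where $e_i$ is the $i$-th elementary symmetric polynomial.

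Take a nonzero homogeneous element of $\Z[\psi,\lambda_1,\dots,\lambda_g]$ of cohomological degree less than $2g$. Substituting $\psi=1$ and $\lambda_i=e_i$ turns it into a nonzero symmetric polynomial of degree at most $g-1$. By Proposition~\ref{prop:gaps}, its pullback to $B\Gm$ is nonzero for some $S$. This proves injectivity.

An integral curve of positive genus has $h^0(\OO(p))=1$. So the connecting map $\LL^\vee=\OO(p)|_p\to\Ho^1(C,\OO)$ is injective at every point of $\Ig$. It is a nowhere vanishing section of $\E^\vee\otimes\LL$. Hence $c_g(\E^\vee\otimes\LL)=0$, which is the stated relation.
\end{proof}

\subsection{Compactified Jacobians}\label{ss:jac}
The description of the compactified Jacobian of $C_B$ by lattices is classical~\cite{Reg}. We include it in order to keep track of the classes $\mu_i$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For $(B,M)\in J_g$, let $\mathcal F$ be the kernel of $\nu_*\OO_{\PP^1}\to\oo/M$. It is a torsion-free sheaf of rank one on $C_B$ with $\chi(\mathcal F)=1-g$, and the section $1$ trivializes it at $\infty$. This defines a morphism
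\[
J_g\to\Jg\times_{\Ig}T_g ,
\]
under which $\mu_i$ pulls back to $c_i(\oo/M)$. We claim that it is bijective.

Take any point $\mathcal F$ of the fiber of $\Jg$ over $C_B$. On the affine line $\PP^1-\{0\}$, the sheaf $\mathcal F$ has a unique trivialization extending the given one at $\infty$. This embeds $\mathcal F$ in the sheaf of rational functions. The sheaf is then determined by its completed stalk at $0$, which is a finitely generated $B$-module $M\subset\C((t))$. Let $w\in M$ have the least possible order $\delta$. Since $wB\subset M\subset t^\delta\oo$, we have $\dim t^\delta\oo/M\le g$. On the other hand,
\[
1-g=\chi(\mathcal F)=1-\delta-\dim t^\delta\oo/M .
\]
Hence $\delta\ge0$, and $M$ has codimension $g$ in $\oo$. This proves the claim.

Both spaces are compact Hausdorff, so the morphism is a homeomorphism. The theorem now follows from Theorem~\ref{thm:J}, Corollary~\ref{cor:core} and Lemma~\ref{lem:LH}.
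\end{proof}

\subsection{Smoothable curves}\label{ss:smoothable}
\subsubsection{}
Let $T_g^{\mathrm{sm}}\subset T_g$ be the closed set of those $B$ with $(C_B,\infty)\in\Sg$. A smooth point can be carried along any deformation, so this condition says that $C_B$ is smoothable. Smoothability of a reduced projective curve depends only on the complete local rings at its singular points~\cite[\S29]{Hart}. Hence $T_g^{\mathrm{sm}}$ is stable under $U$.

We first show that it contains the small primitive cells entirely.

\begin{lem}\label{lem:smoothable}
If $S$ is primitive and $\wt(S)\le g-1$, then $T_S\subset T_g^{\mathrm{sm}}$.
\end{lem}

\begin{proof}
Let $V$ be the span of $1,t,\dots,t^N$. For $y=(C,p,\xi,f)\in Y$, expand the elements of $\Ho^0(C,\OO(Np))$ in $\C((1/t))$ and drop the negative powers of $t$. This map is injective, so we obtain a morphism $\gamma$ from $Y$ to the Grassmannian of $(g+1)$-planes in $V$. Note that $\gamma(\iota(B))=B\cap V$, which determines $B$.

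Let $Y_S\subset Y$ be the open set where $\gamma(y)$ has a basis of the form
\[
t^a+\sum_{\ell\in\N-S}x_{a,\ell}(y)\,t^\ell\qquad(a\in S,\ a\le N).
\]
Here all gaps $\ell$ are allowed, including those below $a$. The set $Y_S$ is stable under $\Gm$, and
\begin{equation}\label{eq:weights}
x_{a,\ell}(s\cdot y)=s^{a-\ell}x_{a,\ell}(y).
\end{equation}
Let $\rho\colon Y_S\to\A^{\wt(S)}$ have as components the $x_{a,\ell}$ with $0<a<\ell$. Then $\rho^{-1}(0)$ is the locus where the Weierstrass semigroup is $S$.

The smooth curves form an open subset of $Y$, which is a manifold, smooth over $\Mg$. By Theorem~\ref{thm:EHK}, it contains a point $y_0\in\rho^{-1}(0)$ at which this fiber has codimension $\wt(S)$. On a general slice of dimension $\wt(S)$ through $y_0$, the map $\rho$ is finite near $y_0$. Hence $\rho$ is open at $y_0$.

Now let $B\in T_S$ have Schubert coordinates $(\beta_{a,\ell})_{0<a<\ell}$. By openness, there are nonzero $s_j\to0$ and smooth curves $y_j\to y_0$ with $\rho(y_j)=(s_j^{\ell-a}\beta_{a,\ell})$. Put $y_j'=s_j\cdot y_j$. By~\eqref{eq:weights}, we have $x_{a,\ell}(y_j')=\beta_{a,\ell}$ for $0<a<\ell$, while $x_{a,\ell}(y_j')\to0$ for $\ell<a$. Hence $\gamma(y_j')\to B\cap V$.

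We also have $\br(y_j')\to0$. By Proposition~\ref{prop:proper} and Lemma~\ref{lem:fiber}, a subsequence of $y_j'$ converges to $\iota(B')$ for some $B'\in T_g$. Continuity of $\gamma$ forces $B'=B$. So $C_B$ is a limit of smooth curves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Put $k=\lfloor\sqrt{g-1}\rfloor$ and
\[
P=\{W\in\Gr_1:\ t^{g+1+k}\oo\subset W_+\subset t^{g+1-k}\oo\}.
\]
This is a Grassmannian of $k$-planes in $\C^{2k}$. It is the union of the cells with $c\le k$ and $F-g\le k$. These cells have dimension at most $k^2\le g-1$. They are primitive, because $3k\le k^2+2\le g+1$ gives
\[
F\le g+k<2(g+1-k)\le 2m .
\]
So $P\subset T_g^{\mathrm{sm}}$ by Lemma~\ref{lem:smoothable}.

Any other cell has $c\ge k+1$ or $F-g\ge k+1$, and so has dimension at least $k+1$. By Proposition~\ref{prop:normal}, its intersection with $T_g^{\mathrm{sm}}$ has $\A^{k+1}$ as a factor. Proposition~\ref{prop:discard} now shows that $\Ho^*(\Gr_1)\to\Ho^*(T_g^{\mathrm{sm}})$ is bijective in degrees $\le2k+1$. We conclude by Corollary~\ref{cor:core} and Lemma~\ref{lem:LH}.
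\end{proof}

\end{document}
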